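\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\DeclareMathOperator{\tr}{tr}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\mm}{\mathsf m}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[The critical point of the Heisenberg ferromagnet]{The critical point of the long-range quantum Heisenberg ferromagnet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the interchange process weighted by $2^{\#\text{cycles}}$, that is, the quantum Heisenberg ferromagnet, on $\Z^d$ with rates of order $|x|^{-d-\alpha}$. For spread-out rates with $\alpha<d/3$ we prove T\'oth's conjecture that infinite cycles appear at a single critical time. We also find the equation of state near this time, and with it three critical exponents. For every $\alpha<d$, with no spread-out assumption, we prove that the spontaneous magnetization is continuous.
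\end{abstract}

\maketitle

\section{Introduction}

In percolation or in the Ising model the order parameter is monotone, so it costs nothing to say that a single critical point separates disorder from order. For the quantum Heisenberg ferromagnet this is a conjecture. T\'oth \cite{T93} expressed the spontaneous magnetization of the model through the long cycles of a weighted interchange process. His conjecture, in the form given by Alon and Kozma \cite[Conjecture 1]{AK13}, asks for a $\beta_c$ such that the magnetization is zero below $\beta_c$ and positive above it. That the nearest neighbour model on $\Z^d$, $d\ge3$, is magnetized at \emph{some} temperatures was shown only this year \cite{OA26}. That proof works at very low temperature and does not reach the transition. The usual tools are not available there, since Griffiths' second inequality fails for this model \cite{HS69}, and so does reflection positivity \cite{Sp85}. In this paper we prove the conjecture for long-range couplings on $\Z^d$, and compute critical exponents. To our knowledge neither was known for the quantum Heisenberg ferromagnet on a Euclidean lattice, for any choice of couplings.

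Here is the model. Let $J:\Z^d\to[0,\infty)$ be symmetric with $\sum_xJ(x)=1$, and periodize it to the torus $\Lambda=(\Z/N\Z)^d$. Every site holds a marble, and the marbles at $x$ and $y$ are swapped at rate $2J(x-y)$. Let $\PP_\beta$ be the law of the permutation at time $\beta$, reweighted by $2^{\#\text{cycles}}$, and let $\ell$ be the length of the cycle through $0$. On the quantum side, let $\sigma_x=(\sigma_x^1,\sigma_x^2,\sigma_x^3)$ be the Pauli matrices at $x$, and put
\[
A=\frac12\sum_{x,y\in\Lambda}J(x-y)\,\sigma_x\cdot\sigma_y,\qquad M=\sum_{x\in\Lambda}\sigma_x^3 .
\]
The value $J(0)$ only adds a constant to $A$. The magnetization in a field $h>0$ and the spontaneous magnetization are
\[
\mm(\beta,h)=\frac{\partial}{\partial h}\lim_{N\to\infty}\frac{\log\tr e^{\beta A+hM}}{|\Lambda|},\qquad
\mm_*(\beta)=\lim_{h\downarrow0}\mm(\beta,h).
\]
We begin with two results which need no further notation.

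\begin{theorem}\label{thm:power}
Let $d\ge1$, and assume that either
\begin{enumerate}
\item $J(x)\propto(L^2+|x|^2)^{-(d+\alpha)/2}$, with $0<\alpha<d/3$ and $L\ge L_0(d,\alpha)$; or
\item $J(x)\propto|x|^{-d-\alpha}$ for $x\ne0$, with $0<\alpha\le\alpha_0(d)$.
\end{enumerate}
Then there is a $\beta_c\in(0,\infty)$ such that
\begin{align*}
\mm_*(\beta)&=0&&\text{and}&\lim_{n\to\infty}\limsup_{N\to\infty}\PP_\beta(\ell>n)&=0&&\text{for all }\beta\le\beta_c,\\
\mm_*(\beta)&>0&&\text{and}&\lim_{n\to\infty}\liminf_{N\to\infty}\PP_\beta(\ell>n)&>0&&\text{for all }\beta>\beta_c.
\end{align*}
Further, as $\beta\downarrow\beta_c$, as $\beta\uparrow\beta_c$ and as $h\downarrow0$ respectively,
\[
\mm_*(\beta)\asymp(\beta-\beta_c)^{1/2},\qquad
\lim_{h\downarrow0}\frac{\mm(\beta,h)}h\asymp\frac1{\beta_c-\beta},\qquad
\mm(\beta_c,h)\asymp h^{1/3}.
\]
\end{theorem}

On $\Z^3$ this covers every $\alpha<1$. For $d\ge7$ it allows $\alpha>2$, where a marble makes jumps of finite variance and the model is expected to behave like the nearest neighbour one \cite{FMN72,Sa73}. The second result has no small parameter.

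\begin{theorem}\label{thm:cont}
Assume that $J(x)\ge c|x|^{-d-\alpha}$ for all large $|x|$, for some $c>0$ and $0<\alpha<d$. Then $\mm_*$ is continuous on $(0,\infty)$ and positive for large $\beta$. For every $\beta$,
\[
\lim_{n\to\infty}\limsup_{N\to\infty}\PP_\beta(\ell>n)\le\mm_*(\beta),
\]
and $\lim_n\liminf_N\PP_\beta(\ell>n)>0$ whenever $\mm_*(\beta)>0$.
\end{theorem}

For example, take the nearest neighbour model on $\Z^3$ and add an arbitrarily small multiple of $|x|^{-5.9}$ to its couplings. This is not expected to change the universality class, which is far from mean-field. By Theorem \ref{thm:cont} the magnetization of the perturbed model has no jump. For percolation the analogous result is due to Berger \cite{B02}.

Theorem \ref{thm:power} follows from a statement which does not involve the shape of $J$. A \emph{decomposition} of $J$ is a representation
\[
J=\int_0^1K_s\,ds
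\]
in which every $K_s$ is a symmetric probability vector on $\Z^d$. One should think of $K_s$ as more and more spread out as $s\to0$. We measure this by
\[
k(s)=\max_xK_s(x),\qquad \kappa(s)=\int_{[-\pi,\pi]^d}|\widehat K_s(\xi)|\,\frac{d\xi}{(2\pi)^d},
\]
which satisfy $k\le\kappa\le1$. Our main theorem is Landau's equation of state.

\begin{theorem}\label{thm:main}
There is an absolute constant $\eps_0>0$ with the following property. Assume that $J$ has a decomposition for which
\[
\eps:=\int_0^1\frac{\kappa(s)}{s^4}\,ds\le\eps_0 .
\]
Then there is a $\beta_c=1+O(\eps)$ such that $\mm_*(\beta)=0$ for $\beta\le\beta_c$ and $\mm_*(\beta)>0$ for $\beta>\beta_c$. If $\beta\le2$, $h>0$ and $\mm=\mm(\beta,h)<\frac14$, then
\begin{equation}\label{eq:state}
\frac h\mm=a\,(\beta_c-\beta)+b\,\mm^2
\end{equation}
for some $a\in[\frac12,2]$ and $b\in[\frac14,\frac12]$ with $a=1+O(\eps)$ and $b=\frac13+O(\eps+\mm^2)$.
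\end{theorem}

In words, the proof goes as follows. Start from independent spins and switch on the couplings $K_s$ from $s=1$ down to $s=0$. The magnetization then solves Burgers' equation with a forcing term, and this term is an average of truncated correlations against $K_s$. We bound it, and its derivatives, using only the Lee-Yang theorem. The bounds are good as long as the zeros of the partition function keep a certain distance from $h=0$. The main difficulty is that an approximate Burgers equation does not exclude a few stray zeros. They are ruled out by a barrier argument, based on an exact inequality for correlations in an imaginary field. Monotonicity in $\beta$ near $\beta_c$ is a conclusion of the proof.

Several ingredients are borrowed. Switching on a long-range kernel scale by scale, so as to get approximate mean-field differential equations, is the method of Hutchcroft \cite{H25} for percolation, where monotonicity and correlation inequalities are at hand. Burgers' equation was used for ferromagnets by Newman \cite{N86}. The idea of following the extreme zero of a stable polynomial with a barrier is taken from Marcus, Spielman and Srivastava \cite{MSS15}. Stable polynomials also play a role in \cite{OA26}, but we use no result from there. Section \ref{sec:complex} contains the correlation estimates, section \ref{sec:state} the proof of Theorem \ref{thm:main}, and section \ref{sec:cycles} the proofs of Theorems \ref{thm:power} and \ref{thm:cont}. We return to T\'oth's conjecture in section \ref{sec:Toth}.

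\section{Notations and preliminaries}\label{sec:notations}

Unless we say otherwise, $C$, $c$ and the constants in $O(\cdot)$ are absolute. Fix a decomposition of $J$ and periodize every $K_s$. In finite volume, $k(s)$ and $\kappa(s)$ will stand for $\max_{x\in\Lambda}K_s(x)$ and $|\Lambda|^{-1}\sum_\xi|\widehat K_s(\xi)|$, with $\xi$ in the dual torus. They still satisfy $k\le\kappa\le1$, and for each $s$ they converge to their values on $\Z^d$ as $N\to\infty$.

Let $A_s$ be defined like $A$, with the couplings $\int_s^1K_r\,dr$. Thus $A_0=A$ and $A_1=0$. Put
\[
Z=\tr e^{\beta A_s+hM},\qquad F=\frac{\log Z}{|\Lambda|},\qquad m=\partial_hF,\qquad\chi=\partial_hm,\qquad W=\frac hm .
\]
These are functions of $(\beta,s,h)$, and we omit arguments which are clear from the context. Let $w=1/\chi|_{h=0}$ be the value of $W$ at $h=0$. Note that $M$ commutes with $A_s$. We write $\langle O\rangle=\tr(e^{\beta A_s}Oe^{hM})/Z$, also for complex $h$.

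We have $\sigma_x\cdot\sigma_y=2T_{xy}-1$ for $x\ne y$, where $T_{xy}$ swaps the two spins. This gives T\'oth's representation \cite{T93}. With $\PP_\beta$ and $\EE_\beta$ defined from the couplings of $A_s$, it reads
\begin{equation}\label{eq:toth}
\frac{Z(h)}{Z(0)}=\EE_\beta\prod_{\text{cycles }\gamma}\cosh(h|\gamma|),\qquad
\langle\sigma_0\cdot\sigma_x\rangle_{h=0}=3\,\PP_\beta(0\sim x),
\end{equation}
where $0\sim x$ means that the two sites lie on one cycle. For $h>0$ the first formula shows that $m$ is an average of $\tanh(h\ell)$. Hence $\tanh h\le m<1$ and $w\le1$. Also $\chi>0$, since $|\Lambda|\chi$ is the variance of $M$.

For $b\in(\C^3)^\Lambda$ write $b\cdot\sigma=\sum_{x,j}b_x^j\sigma_x^j$ and $\|b\|=\max|b^j_x|$. Let $e_j$ be the constant unit field in direction $j$. Define
\[
\mathcal T=\big\{b:\Re b_x^3>|(\Im b_x^1,\Im b_x^2)|\ \ \forall x\big\},\qquad
\mathcal U=\{i\sigma^3\pm\sigma^1,\ i\sigma^3\pm\sigma^2\}.
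\]
The matrices in $\mathcal U$ have square $0$ and norm $2$. We need the Lee-Yang theorem of Asano \cite{A70} and Suzuki and Fisher \cite{SF71} with complex transverse fields (compare \cite{D79}). A proof is included in the appendix.

\begin{lemma}\label{lem:LY}
Let $x\ne y$ and $U,U'\in\mathcal U$. Then
\[
\tr\big(e^{\beta A_s}(1+uU_x)(1+vU'_y)e^{b\cdot\sigma}\big)\ne0
\]
if $b\in\mathcal T$ and $\Im u,\Im v\le0$, and also if $-b\in\mathcal T$ and $\Im u,\Im v\ge0$.
\end{lemma}

In particular the even function $Z(h)$ has only imaginary zeros $\pm i\theta_n$, with $0<\theta_1\le\theta_2\le\dotsb$. By Hadamard's theorem,
\begin{equation}\label{eq:zeros}
m(h)=\frac1{|\Lambda|}\sum_n\frac{2h}{h^2+\theta_n^2},\qquad
\mu(\theta):=-i\,m(i\theta)=\frac1{|\Lambda|}\sum_n\frac{2\theta}{\theta_n^2-\theta^2}.
\end{equation}
So $W$ increases with $h>0$, and $\mu$ increases strictly convexly from $0$ to $\infty$ on $[0,\theta_1)$. Moreover
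\begin{equation}\label{eq:Ww}
w\le W\le w\Big(1+\frac{h^2}{\theta_1^2}\Big),\qquad\mu(\theta)\le\frac{4\theta}{3w}\quad\text{for }0\le\theta\le\frac{\theta_1}2 .
\end{equation}

\begin{lemma}\label{lem:strict}
If $0<h'\le h$ and $m(h)\ge\delta>0$, then
\[
\frac{m(h')}{h'}\ge\Big(1+\frac{\delta^2}8\Big(1-\frac{h'^2}{h^2}\Big)\Big)\frac{m(h)}h .
\]
\end{lemma}

\begin{proof}
Put $f(h)=m(h)/h$ and $S=2|\Lambda|^{-1}\sum_n(h^2+\theta_n^2)^{-2}$, and let $H=2h/\delta$. By \eqref{eq:zeros}, $f(h')-f(h)\ge(h^2-h'^2)S$ and $f(h)-f(H)\le H^2S$. But $f(H)\le1/H\le f(h)/2$, so $S\ge\delta^2f(h)/(8h^2)$.
\end{proof}

It is standard \cite{Si93} that $F$ converges as $N\to\infty$, and that it is Lipschitz in $\beta$ and $s$, locally uniformly. By \eqref{eq:zeros} and Vitali's theorem the limit is analytic in $h>0$, and it is convex. Hence $m$ converges for $h>0$ to a jointly continuous function $\mm(\beta,s,h)$, with $\mm(\beta,0,h)=\mm(\beta,h)$. For the same reason $m(\beta,t_N,h)\to\mm(\beta,h)$ if $t_N\to0$. Being an infimum of continuous functions, $\mm_*$ is upper semicontinuous.

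Finally, for a symmetric probability vector $K$ on $\Lambda$ put
\[
E_K=\sum_xK(x)\big(\langle\sigma_0\cdot\sigma_x\rangle-m^2\big),
\]
and let $E=E_{K_s}$. It is an even function of $h$. We have $\partial_sF=-\frac\beta2(m^2+E)$, and so
\begin{equation}\label{eq:burgers}
\partial_sm+\beta m\,\partial_hm=-\tfrac\beta2E_h,\qquad m|_{s=1}=\tanh h .
\end{equation}
Subscripts $h$ and $\beta$ denote partial derivatives. Derivatives in $s$ exist for almost every $s$. This suffices, because everything is a smooth function of the couplings, and these are Lipschitz in $s$.

\section{Correlations in a complex field}\label{sec:complex}

In this section $\beta$, $s$ and $K$ are arbitrary and fixed, and $k$ and $\kappa$ are those of $K$. We start on the imaginary axis.

\begin{lemma}\label{lem:D}
Let $x\ne y$, $U,U'\in\mathcal U$, and $h=i\theta$ with $-\theta_1<\theta<\theta_1$. Then $D:=\mu^2-\langle U_xU'_y\rangle$ satisfies $D\ge0$ and $|\partial_\theta D|\le2\sqrt D\,\mu'$.
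\end{lemma}

\begin{proof}
By rotation invariance about the third axis, $\langle U_x\rangle=\langle U_y'\rangle=-\mu$. So
\begin{equation}\label{eq:quad}
\langle(1+uU_x)(1+uU'_y)\rangle=(1-\tau_+u)(1-\tau_-u),\qquad\tau_\pm=\mu\pm\sqrt D .
\end{equation}
Let $\theta$ move off the real line. Lemma \ref{lem:LY} shows that $\Im\tau_\pm\le0$ when $\Im\theta<0$, and that $\Im\tau_\pm\ge0$ when $\Im\theta>0$. Hence $\tau_\pm$ are real for real $\theta$, that is, $D\ge0$. Where $D>0$ they are analytic, and the same inequalities give $\tau_\pm'\ge0$. This says that $|\partial_\theta\sqrt D|\le\mu'$. Where $D=0$ we are at a minimum of $D$, so $\partial_\theta D=0$.
\end{proof}

\begin{corollary}\label{cor:imag}
For $0\le\theta<\theta_1$ we have $|\partial_\theta E_K(i\theta)|\le5\sqrt k\,\mu'(\theta)^{3/2}$.
\end{corollary}

\begin{proof}
Put $G_x=\langle\sigma_0^3\sigma_x^3\rangle+\mu^2$, so that $\sum_xG_x=\mu'$. Let $x\ne0$. Taking $U=i\sigma^3+\sigma^1$ and $U'=i\sigma^3\pm\sigma^1$ in lemma \ref{lem:D} gives $D_\pm=G_x\mp\langle\sigma_0^1\sigma_x^1\rangle$. Hence $D_++D_-=2G_x$ and
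\[
\langle\sigma_0\cdot\sigma_x\rangle-m^2=G_x+2\langle\sigma_0^1\sigma_x^1\rangle=\tfrac12(3D_--D_+).
\]
The $\theta$-derivative of this is at most $(3\sqrt{D_-}+\sqrt{D_+})\mu'\le5\sqrt{G_x}\,\mu'$ in absolute value. The same bound holds for $x=0$, where the left-hand side is $3+\mu^2$ and $G_0=1+\mu^2$. By Cauchy-Schwarz, $\sum_xK(x)\sqrt{G_x}\le\sqrt{k\mu'}$.
\end{proof}

Next we turn a gap on the imaginary axis into a zero-free polydisc. The argument is the one used by Rudin \cite{R71} for the edge-of-the-wedge theorem.

\begin{lemma}\label{lem:wedge}
Let $P$ be an entire function on $\C^n$. Assume that $P\ne0$ when all variables are in the open upper half plane, when all are in the open lower half plane, and at $(\lambda,\dotsc,\lambda)$ for $\lambda\in[-1,1]$. Then $P\ne0$ on the open unit polydisc.
\end{lemma}

\begin{proof}
For $z$ in the open polydisc and $|\lambda|\le1$ put
\[
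f_z(\lambda)=P\Big(\frac{z_1+\lambda}{1+z_1\lambda},\dotsc,\frac{z_n+\lambda}{1+z_n\lambda}\Big).
\]
If $|\lambda|=1$, the $j$th argument has imaginary part $(1-|z_j|^2)\Im\lambda/|1+z_j\lambda|^2$, and it equals $\lambda$ if $\lambda=\pm1$. So $f_z$ has no zeros on the unit circle, and the number of its zeros in the disc does not depend on $z$. For $z=0$ there are none. Hence $P(z)=f_z(0)\ne0$.
\end{proof}

\begin{lemma}\label{lem:E}
There is an absolute constant $c_1\in(0,1)$ for which the following holds.
\begin{enumerate}
\item If $0<R\le\min\{\theta_1/2,w\}$, then on the complex disc $|h|\le c_1R$ we have $|E_K|\le Ck/w$ and $|\partial_\beta E_K|\le C\kappa/R^2$.
\item If $0<R\le1$, then on the complex disc $|h-R|\le c_1R$ we have $|E_K|\le Ck/W(R)$ and $|\partial_\beta E_K|\le C\kappa/R^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b_0=0$ and $\bar m=R/w$ in case (1), and $b_0=Re_3$ and $\bar m=m(R)$ in case (2). Write
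\[
\langle O\rangle_b=\frac{\tr(e^{\beta A_s}Oe^{b\cdot\sigma})}{\tr(e^{\beta A_s}e^{b\cdot\sigma})}.
\]
We first show that if $\|b-b_0\|\le R/6$, then the denominator is not zero and
\begin{equation}\label{eq:poly}
|\langle\sigma_x^j\rangle_b|\le C\bar m,\qquad|\langle\sigma_x^j\sigma_y^j\rangle_b|\le C .
\end{equation}
Since $\mathcal U$ spans the Pauli matrices, it is enough to bound $\langle U_x\rangle_b$ and $\langle U_xU'_y\rangle_b$ for $x\ne y$.

In case (1), apply lemma \ref{lem:wedge} to
\[
P(z,u,v)=\tr\Big(e^{\beta A_s}(1+\tfrac u5U_x)(1+\tfrac v5U'_y)\exp\Big(\frac R4\sum_{x'\in\Lambda}\sum_{X\in\mathcal U}z_{x',X}X_{x'}\Big)\Big).
\]
The two half plane conditions hold by lemma \ref{lem:LY}. On the diagonal the exponential is $e^{iR\lambda M}$, so by \eqref{eq:quad} we get $Z(iR\lambda)(1-\tau_+\lambda/5)(1-\tau_-\lambda/5)$. Here $|\mu|\le\frac43$ by \eqref{eq:Ww}. As $D\le2$ at $\theta=0$, lemma \ref{lem:D} gives $\sqrt D\le\sqrt2+\frac43$. Hence $|\tau_\pm|<5$, and $P\ne0$ on the diagonal segment. So $P\ne0$ on the unit polydisc. Every $b\cdot\sigma$ with $\|b\|<R/3$ can be written as the exponent above with all $|z_{x',X}|<1$. Taking $u=v=0$ shows that the denominator is not zero. Taking $u=v$ gives a quadratic polynomial with constant term $1$ and no zeros in the unit disc, so $|\langle U_xU'_y\rangle_b|\le25$. The same argument with the single factor $1+ruU_x$, for any $r<1/\mu(R)$, gives $|\langle U_x\rangle_b|\le\mu(R)\le\frac43\bar m$.

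In case (2), every $b$ with $\|b-b_0\|<R/3$ lies in $\mathcal T$. For such $b$ lemma \ref{lem:LY} shows that the denominator is not zero, and that
\[
\langle U_x\rangle_b\qquad\text{and}\qquad\frac{\langle(1-iU_x)U'_y\rangle_b}{\langle1-iU_x\rangle_b}
\]
are analytic with nonnegative imaginary parts. At $b_0$ their absolute values are $\bar m$ and at most $6$. An analytic map $\psi$ from the unit disc to the closed upper half plane has $|\psi(\frac12)|\le4|\psi(0)|$. Applying this on complex lines through $b_0$ finishes the proof of \eqref{eq:poly}.

The exponential map of $\mathfrak{sl}_2(\C)$ is locally invertible at $h\sigma^3$ for $|h|\le2$. So if $c_1$ is small, $h$ is in the given disc and $\|b\|\le c_1R$, then $e^{b\cdot\sigma}e^{hM}=e^{B\cdot\sigma}$ for some $B=B(h,b)$ with $\|B-b_0\|\le R/6$. Now
\[
E_K=\sum_j\frac{d}{du}\Big|_{u=0}\langle\sigma^j_0\rangle_{B(h,\,uKe_j)},
\]
where $Ke_j$ is the field $x\mapsto K(x)e_j$, of norm $k$. Cauchy's estimate and \eqref{eq:poly} give $|E_K|\le Ck\bar m/R$, which is the first claim in both cases.

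For the second, let $f(b)=\log\tr(e^{\beta A_s}e^{b\cdot\sigma}e^{hM})$. By translation invariance and Fourier inversion,
\[
E_K=\frac1{|\Lambda|^2}\sum_{j,\xi}\widehat K(\xi)\,\frac{\partial^2}{\partial u\,\partial v}\Big|_{u=v=0}f\big((ue^{i\xi\cdot x}+ve^{-i\xi\cdot x})e_j\big).
\]
By \eqref{eq:poly}, $\partial_\beta f(b)=\langle A_s\rangle_B$ is $O(|\Lambda|)$ for $\|b\|\le c_1R$. Cauchy's estimate in $u$ and $v$ gives $|\partial_\beta E_K|\le C\kappa/R^2$.
\end{proof}

\section{The equation of state}\label{sec:state}

This section proves Theorem \ref{thm:main}. We begin with a comparison along straight lines in the $(s,h)$ plane, which holds for any decomposition.

\begin{lemma}\label{lem:line}
There is an absolute constant $C_0$ for which the following holds. Let $\delta>0$, let $h(s)=h_0+a\delta s$ take values in $(0,1]$ on $[t_0,t_1]$, and put $\tilde m(s)=m(s,h(s))$. Assume that
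\[
e:=C_0\beta\delta\int_{t_0}^{t_1}\frac{k(s)}{h(s)^2}\,ds\le\frac\delta2 .
\]
\begin{enumerate}
\item If $a\le\beta$ and $\tilde m(t_1)>\delta+e$, then $\tilde m(t_0)>\delta$.
\item If $a\ge\beta$ and $\tilde m(t_0)>\delta$, then $\tilde m(t_1)\ge\delta-e$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:burgers}, $\tilde m'=(a\delta-\beta\tilde m)\chi-\frac\beta2E_h$. Lemma \ref{lem:E}(2) and Cauchy's estimate give $|E_h|\le C_0k\tilde m/h^2$. In case (1) we get $\tilde m'\le C_0\beta\delta k/h^2$ wherever $\delta\le\tilde m\le2\delta$, so $\tilde m$ cannot climb from $\delta$ to above $\delta+e$. In case (2) we get $\tilde m'\ge-C_0\beta\delta k/h^2$ wherever $\tilde m\le\delta$.
\end{proof}

\begin{corollary}\label{cor:line}
In infinite volume, let $\delta>0$ and $0<t\le1$ satisfy $\beta\delta t<1$ and
\[
e(t):=\frac{C_0}{\beta\delta}\int_0^t\frac{k(s)}{s^2}\,ds<\frac\delta2 .
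\]
If $\mm(\beta,t,\beta\delta t)>\delta+e(t)$, then $\mm_*(\beta)\ge\delta$. If $\mm_*(\beta)>\delta$, then $\mm(\beta,t,\beta\delta t)\ge\delta-e(t)$.
\end{corollary}

\begin{proof}
Use lemma \ref{lem:line} on $[0,t]$ with $a=\beta$ and a small $h_0>0$. By dominated convergence, the limit of $e$ as $N\to\infty$ is at most $e(t)$. Then let $h_0\downarrow0$.
\end{proof}

From here until the proof of the theorem, we fix $N$, $0<\beta\le2$ and $0<t\le\frac14$, and assume that on the torus
\begin{equation}\label{eq:small}
\int_t^1\frac{\kappa(s)}{s^4}\,ds\le2\eps .
\end{equation}
The bound $\eps_0$ on $\eps$ is chosen after all other constants. For $h\ge0$ define
\[
Y=\frac{1/\chi-W}{m^2},\qquad V=\frac{m_\beta}{m\chi}.
\]
Both are smooth at $h=0$, and $Y\ge0$ because $W$ increases. To see their meaning, use $q=m^2$ instead of $h$ as a variable. Then
\begin{equation}\label{eq:meaning}
\frac{\partial W}{\partial q}\Big|_\beta=\frac Y2,\qquad\frac{\partial W}{\partial\beta}\Big|_q=-V .
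\end{equation}
We will show that $Y\approx\frac23$ and $V\approx1-t$ at $s=t$, by following the characteristics $dh/ds=\beta m$ of \eqref{eq:burgers}. Write $\dot f=\partial_sf+\beta m\,\partial_hf$.

Let $c_2=c_1/160$. Call a point $(s,h)\in[t,1]\times[0,\infty)$ \emph{regular} if $m\le\frac12$, $W\ge s/4$, and at least one of the following holds:
\[
\text{(a) }\ \theta_1\ge\frac{w^{3/2}}{40}\ \text{ and }\ h\le c_2w^{3/2};\qquad\qquad
\text{(b) }\ m\ge\frac{c_2\sqrt s}4 .
\]

\begin{lemma}\label{lem:ode}
At a regular point,
\begin{align*}
|\dot m|&\le\frac{C\kappa}{s^3}\,m,&|\dot W-\beta|&\le\frac{C\kappa}{s^2},\\
|\dot Y|&\le\frac{C\kappa}{s^3}(1+Y^2),&|\dot V+1|&\le\frac{C\kappa}{s^4}(1+Y)(1+|V|).
\end{align*}
\end{lemma}

\begin{proof}
Equation \eqref{eq:burgers} and its derivatives in $h$ and $\beta$ read
\[
\dot m=-\tfrac\beta2E_h,\qquad\dot\chi=-\beta\chi^2-\tfrac\beta2E_{hh},\qquad
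\dot m_\beta=-(m+\beta m_\beta)\chi-\tfrac12\partial_\beta(\beta E_h).
\]
Together with $\dot h=\beta m$ and $1/\chi=W+m^2Y$, they give
\begin{align*}
\frac{\dot m}m&=-\frac\beta2\,W\frac{E_h}h,\qquad\qquad\dot W=\beta+\frac\beta2\,W^2\frac{E_h}h,\\
\dot Y&=\frac\beta2\Big(Y(2W+m^2Y)E_{hh}+2YW\frac{E_h}h+W^4\,\frac{E_{hh}-E_h/h}{h^2}\Big),\\
\dot V&=-1-\frac W{2\chi}\,\frac{\partial_\beta(\beta E_h)}h+\frac\beta2\,V\Big(\frac{E_{hh}}\chi+W\frac{E_h}h\Big).
\end{align*}
At $h=0$ these hold by continuity.

In case (a) put $\rho=\sqrt W$ and use lemma \ref{lem:E}(1) with $R=w^{3/2}/80$. Here $h\le c_1R/2$, and $w\le W\le2w$ by \eqref{eq:Ww}. In case (b) put $\rho=m$ and use lemma \ref{lem:E}(2) with $R=h$, which is allowed because $\tanh h\le\frac12$. In both cases $R\asymp W\rho$, $m\le C\rho$, and $W,\rho^2\ge cs$. Cauchy's estimates, combined in case (a) with the fact that $E$ is even, give
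\[
\frac{|E_h|}h+|E_{hh}|\le\frac{C\kappa}{W^3\rho^2},\qquad
\frac{|E_{hh}-E_h/h|}{h^2}\le\frac{C\kappa}{W^5\rho^4},\qquad
\frac{|\partial_\beta E_h|}h\le\frac{C\kappa}{W^4\rho^4}.
\]
Insert these above, and use $1/\chi\le C(1+Y)(W+\rho^2)$.
\end{proof}

It remains to find regular points, and for this we must locate the first zero. Let $t_*$ be the smallest number in $[t,1]$ such that $w(s)\ge s/4$ for all $s\in[t_*,1]$. Recall that $w(1)=1$.

\begin{lemma}\label{lem:gap}
For all $s\in[t_*,1]$ we have $\theta_1(s)\ge w(s)^{3/2}/40$.
\end{lemma}

\begin{proof}
Both sides are continuous in $s$, and $\theta_1(1)=\pi/2$. So it is enough to assume the inequality on $[s,1]$, for some $s\ge t_*$, and to prove that it is strict at $s$.

The points $(r,0)$ with $r\in[s,1]$ are then regular, and they form a characteristic. We have $Y(1,0)=\frac23$. Lemma \ref{lem:ode} and \eqref{eq:small} therefore give
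\begin{equation}\label{eq:wflow}
Y(r,0)\le1,\qquad|w(r)-w(s)-\beta(r-s)|\le C\eps r^2\qquad(s\le r\le1).
\end{equation}
By \eqref{eq:meaning}, the coefficient of $\theta^3$ in $\mu(r,\theta)$ is $Y(r,0)/(2w(r)^4)$. By \eqref{eq:zeros}, it follows that
\begin{equation}\label{eq:cubic}
\mu(r,\theta)\le\frac\theta{w(r)}+\frac{\theta^3}{w(r)^4}\qquad\text{for }0\le\theta\le\frac{\theta_1(r)}2 .
\end{equation}

Write $w=w(s)$. Let $s_0$ be the first $r\ge s$ with $w(r)=900w$, or $s_0=1$ if there is none. Put $w_0=w(s_0)$, so that $s_0\le4w_0\le3600w$. For $r\in[s,s_0]$ define the barrier
\[
\lambda(r)=\frac w2+\beta(r-s),\qquad g(r)=\max_{0\le\theta<\theta_1(r)}\big(\theta-\lambda(r)\mu(r,\theta)\big).
\]
Clearly $g(r)<\theta_1(r)$. By \eqref{eq:wflow} and $r\le3600w$ we have $\lambda(r)\le w(r)-\frac38w$. Since $\mu$ is strictly convex and $\mu'(0)=1/w(r)$, the maximum is attained at the unique $\theta>0$ for which $\lambda\mu'=1$. This point depends smoothly on $\lambda$ and on the couplings.

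On the imaginary axis \eqref{eq:burgers} becomes $\partial_r\mu=-\beta\mu\mu'+\frac\beta2\partial_\theta E(i\theta)$. At the maximum the Burgers term cancels against the derivative of $\lambda$:
\[
g'(r)=-\beta\mu-\lambda\,\partial_r\mu=-\frac{\lambda\beta}2\,\partial_\theta E(i\theta).
\]
Corollary \ref{cor:imag} gives $|g'|\le5\sqrt{\kappa/\lambda}$, however close to $\theta_1$ the maximum may be. So by Cauchy-Schwarz and \eqref{eq:small},
\[
|g(s)-g(s_0)|\le5\Big(\frac{2s_0}w\Big)^{1/2}\big(2\eps s_0^4\big)^{1/2}\le C\sqrt\eps\,w^2 .
\]

To bound $g(s_0)$ from below take $\theta=w_0\sqrt w/3$. If $w_0=900w$, then $\theta=w_0^{3/2}/90\le\theta_1(s_0)/2$. Otherwise $s_0=1$ and $\theta\le\frac13\le\theta_1(1)/2$. So \eqref{eq:cubic} applies, and
\[
g(s_0)\ge\theta\cdot\frac{3w}{8w_0}-\frac{\theta^3}{w_0^3}=\Big(\frac18-\frac1{27}\Big)w^{3/2}.
\]
As $w\le1$ and $\eps$ is small, $\theta_1(s)>g(s)\ge w^{3/2}/20$.
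\end{proof}

\begin{lemma}\label{lem:regular}
Let $(s,h)\in[t,1]\times[0,\infty)$ have $m\le\frac12$. If $s\ge t_*$, the point is regular. If $s<t_*$, then $\beta\ge\frac12$, and the point is regular provided that $W\ge s/3$.
\end{lemma}

\begin{proof}
Let $s\ge t_*$. Then $W\ge w\ge s/4$. By lemma \ref{lem:gap} and \eqref{eq:Ww},
\begin{equation}\label{eq:linear}
m(s,h)\ge\frac{16h}{17w}\qquad\text{for }h\le c_2w^{3/2}.
\end{equation}
If $h\le c_2w^{3/2}$ then (a) holds. Otherwise (b) holds, by \eqref{eq:linear} and the monotonicity of $m$ in $h$.

Now let $s<t_*$. Then $w(t_*)=t_*/4$. By \eqref{eq:wflow}, $\beta(1-t_*)=1-t_*/4+O(\eps)$, so $\beta\ge\frac12$. Put $\delta=c_2\sqrt{t_*}/4$ and consider the line $h(r)=\delta r/3$ on $[s,t_*]$. By \eqref{eq:linear}, $m(t_*,h(t_*))\ge\frac{64}{51}\delta>\frac54\delta$. The error in lemma \ref{lem:line} is $e\le C\eps t_*^2/\delta\le\delta/4$. Part (1) of that lemma gives $m(s,\delta s/3)>\delta$, that is, $W(s,\delta s/3)<s/3$. Since $W$ and $m$ increase with $h$, the assumption $W(s,h)\ge s/3$ forces $m(s,h)>\delta$. So (b) holds.
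\end{proof}

\begin{lemma}\label{lem:YV}
If $m\le\frac14$ and $W\ge t/2$ at the point $(t,h)$, then at this point $Y\in[\frac12,1]$, $Y=\frac23+O(\eps+m^2)$ and $V=1-t+O(\eps)$.
\end{lemma}

\begin{proof}
Follow the characteristic through $(t,h)$ as $s$ increases. As long as it consists of regular points, lemma \ref{lem:ode} gives
\[
m(s)=m(t)(1+O(\eps))\le\tfrac13,\qquad W(s)\ge\tfrac t2+\beta(s-t)-C\eps s^2 .
\]
If $\beta\ge\frac12$, the second bound exceeds $s/3$. By lemma \ref{lem:regular} and continuity, the characteristic is therefore regular all the way to $s=1$. There $m=\tanh h$, so $V=0$ and
\[
Y=\tfrac23+\tfrac45m^2+\tfrac67m^4+\dotsb\in[\tfrac23,\tfrac45].
\]
Integrate the inequality for $\dot Y$ back to $s=t$ using \eqref{eq:small}, and then do the same for $\dot V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By dominated convergence we may choose $t=t_N\to0$ so that \eqref{eq:small} holds for all large $N$. Regard $W$ at $s=t$ as a function of $(\beta,q)\in[0,2]\times[0,\frac1{16}]$. By \eqref{eq:meaning} and lemma \ref{lem:YV}, on the set $\Omega=\{W\ge t/2\}$ we have
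\begin{equation}\label{eq:grad}
\partial_\beta W=-1+O(\eps+t),\qquad\partial_qW=\tfrac13+O(\eps+q)\in[\tfrac14,\tfrac12].
\end{equation}
Since $W(0,0)=1$, the function $W(\cdot,0)$ decreases until it reaches $t/2$, at some $\beta_N=1+O(\eps+t)$. As $W$ increases with $q$, the set $\Omega$ contains all points with $\beta\le\beta_N$. If $(\beta,q)\in\Omega$ and $\beta>\beta_N$, then by \eqref{eq:grad} $\Omega$ contains the segment from $(\beta,q)$ to $(\beta_N,q)$. So every $(\beta,q)\in\Omega$ is joined to $(\beta_N,0)$ inside $\Omega$ by two segments parallel to the axes. Integrating \eqref{eq:grad} along them gives
\[
W=\tfrac t2+a(\beta_N-\beta)+bq,
\]
with $a=1+O(\eps+t)$ and with $b=\frac13+O(\eps+q)$ in $[\frac14,\frac12]$.

Pass to a subsequence along which $\beta_N$ converges, and call the limit $\beta_c$. If $h>0$ and $\mm(\beta,h)<\frac14$, then $m(\beta,t_N,h)\to\mm(\beta,h)$, and the corresponding point is in $\Omega$ for large $N$. This proves \eqref{eq:state}.

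Let $\beta\le\beta_c$. By \eqref{eq:grad}, $W(\beta,\frac1{25})\ge\frac1{100}-o(1)$, and so $\mm(\beta,h)\le\frac15$ for $h<\frac1{500}$. For such $h$, \eqref{eq:state} gives $\mm^3\le4h$. Hence $\mm_*(\beta)=0$.

Let $\beta_c<\beta\le2$. If $\mm_*(\beta)$ were $0$, the right-hand side of \eqref{eq:state} would be negative for small $h$, which is impossible.

Finally let $\beta>2$. Take $\delta=\frac14$ and $t=3/(2\beta)$ in corollary \ref{cor:line}. Then $\mm(\beta,t,\beta\delta t)\ge\tanh\frac38>\frac13$ and $e(t)\le C\eps<\frac1{12}$. So $\mm_*(\beta)\ge\frac14$.
\end{proof}

\section{Long cycles and power laws}\label{sec:cycles}

In this section constants may depend on $d$. They may also depend on $\alpha$, except in the last paragraph, and in the first proof they may depend on $J$.

\begin{proof}[Proof of Theorem \ref{thm:cont}]
For all large $j$, take out of $J$ a mass $c2^{-j\alpha}$, spread uniformly on the shell $2^j\le|x|<2^{j+1}$. Let $K_s$ be uniform on this shell for $s$ in an interval of length $c2^{-j\alpha}$, with larger $j$ placed closer to $0$. On what is left of $[0,1]$, let $K_s$ be the normalized remainder of $J$. On the $j$th interval $s\asymp2^{-j\alpha}$ and $k\asymp2^{-jd}$. Since $\alpha<d$,
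\begin{equation}\label{eq:weak}
\int_0^1\frac{k(s)}{s^2}\,ds<\infty .
\end{equation}
This is all we use. The last paragraph of the previous proof now shows that $\mm_*(\beta)\ge\frac14$ for large $\beta$.

Let $0<\delta'<\delta<\mm_*(\beta)$. By corollary \ref{cor:line}, $\mm(\beta,t,\beta\delta t)\ge\delta-o(1)$ as $t\to0$. Lemma \ref{lem:strict} passes to the limit $N\to\infty$. It provides an $\eta>0$ such that
\begin{equation}\label{eq:gain}
\mm(\beta,t,\beta\delta't)\ge\delta'+\eta\qquad\text{for all small }t.
\end{equation}
Fix $t$ so small that the error $e(t)$ corresponding to $\delta'$ is less than $\eta/2$ and $\delta'/4$. By continuity, the first condition of corollary \ref{cor:line} holds with $\delta'$ for all $\beta'$ near $\beta$. So $\mm_*(\beta')\ge\delta'$ for these $\beta'$. Thus $\mm_*$ is lower semicontinuous, and hence continuous.

We turn to cycles. Recall the Peierls-Bogoliubov inequality
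\[
\log\tr e^{X+X'}\ge\log\tr e^X+\frac{\tr(X'e^X)}{\tr e^X}
\]
for Hermitian $X$ and $X'$. Keep $\beta$, $\delta'$ and $\eta$ as above, and put $h=\beta\delta't$ and $m=m(t,h)$. Apply the inequality with $X=\beta A_t+hM$ and $X+X'=\beta A_0$. In the state $(t,h)$ lemma \ref{lem:E}(2) gives $|E_{K_s}|\le Ck(s)/h$. Hence, with arguments $(s,h)$,
\[
F(0,0)\ge F(t,h)+\frac{\beta tm^2}2-hm-\frac{C\beta}h\int_0^tk(s)\,ds .
\]
Since $W$ increases, $F(t,h)-F(t,0)\ge hm/2$. Therefore
\[
F(0,0)-F(t,0)\ge\frac{\beta t}2\,m(m-\delta')-\frac C{\delta't}\int_0^tk(s)\,ds .
\]
On the other hand, the same inequality with $X=\beta A_0$ and $X+X'=\beta A_t$, together with \eqref{eq:toth}, gives
\[
F(0,0)-F(t,0)\le\frac{3\beta}2\int_0^t\sum_xK_s(x)\PP_\beta(0\sim x)\,ds
\le\frac{3\beta}2\int_0^t\big(\PP_\beta(\ell>n)+nk(s)\big)\,ds .
\]
Let $N\to\infty$ and then $t\to0$. By \eqref{eq:weak}, $\int_0^tk=o(t^2)$. By \eqref{eq:gain} we get $\liminf_N\PP_\beta(\ell>n)\ge\delta'\eta/3$ for every $n$.

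For the upper bound let $\beta$ be arbitrary. By \eqref{eq:toth}, Jensen's inequality and translation invariance,
\[
F(0,h)-F(0,0)\ge\EE_\beta\frac{\log\cosh(h\ell)}\ell\ge\Big(h-\frac{\log2}n\Big)\PP_\beta(\ell>n).
\]
Let $N\to\infty$ and $n\to\infty$, divide by $h$, and let $h\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:power}]
It is enough to find a decomposition with $\eps\le\eps_0$. Indeed, Theorem \ref{thm:main} then gives $\beta_c$, and Theorem \ref{thm:cont} gives the statements on cycles. Since $\mm_*$ is continuous and vanishes on $(0,\beta_c]$, equation \eqref{eq:state} applies for small $h$ whenever $\beta$ is below or slightly above $\beta_c$. The three exponents are read from it.

In case (1), put $\nu=(d+\alpha)/2$ and write
\[
(L^2+|x|^2)^{-\nu}=\frac1{\Gamma(\nu)}\int_0^\infty u^{\nu-1}e^{-uL^2}e^{-u|x|^2}\,du .
\]
So $J$ is a mixture of the probability vectors $K=e^{-u|x|^2}/S(u)$, where $S(u)=\sum_xe^{-u|x|^2}\asymp1+u^{-d/2}$. We take $s$ to be the distribution function of the mixing measure. By Poisson summation $\widehat K\ge0$, so $\kappa=K(0)\le Cu^{d/2}$. In the variable $y=uL^2$, and for $L\ge1$, we have
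\[
\kappa\le CL^{-d}y^{d/2},\qquad ds\le Cy^{\alpha/2-1}(1+y^{d/2})e^{-y}\,dy,\qquad s\ge c\min\{1,y^{\alpha/2}\}.
\]
Near $y=0$ the integrand of $\eps$ is at most $CL^{-d}y^{(d-3\alpha)/2-1}$. As $3\alpha<d$, we get $\eps\le CL^{-d}$.

In case (2) assume $\alpha\le d/12$. Let $K_s$ run through the normalized restrictions of $J$ to the shells $2^j\le|x|<2^{j+1}$, $j\ge0$, with larger $j$ closer to $s=0$. Since $\sum_{x\ne0}|x|^{-d-\alpha}\asymp1/\alpha$, the $j$th shell occupies an interval of length at most $C\alpha2^{-j\alpha}$, on which $s\ge c2^{-j\alpha}$. By Parseval, $\kappa\le\|K_s\|_2\le C2^{-jd/2}$ there. So $\eps\le C\alpha\sum_j2^{-j(d/2-3\alpha)}\le C\alpha$.
\end{proof}

\section{T\'oth's conjecture}\label{sec:Toth}

In \cite{AK13} the conjecture is stated for the nearest neighbour model on $\Z^3$, in terms of the probability that $\ell>n$ in large boxes. Theorem \ref{thm:power} is this statement for long-range rates, with tori in place of boxes. The complete graph was solved by T\'oth \cite{T90} and Penrose \cite{P91}, and was treated by representation theory in \cite{AK21}. For long-range Ising models the same exponents go back to Aizenman and Fern\'andez \cite{AF88}, whose proof rests on correlation inequalities and infrared bounds.

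We have not proved the uniqueness of the transition for rates of finite range, in any dimension. For such rates $\kappa$ is bounded below and $\eps=\infty$. This is more than a technicality. Our proof needs a family of \emph{ferromagnets} which reaches the given model by adding more and more spread-out couplings, and a finite range model has no such family.

For long-range rates the exponents of Theorem \ref{thm:power} are predicted to hold when $d>2\min\{\alpha,2\}$ \cite{FMN72}, so the condition $\alpha<d/3$ should not be sharp. The integral of $\kappa(s)s^{-3}$ is finite exactly when $\alpha<d/2$. The fourth power comes from the last estimate of lemma \ref{lem:ode}, and ultimately from bounding the energy per site by a constant in \eqref{eq:poly}.

Alon and Kozma also state the conjecture without the weight $2^{\#\text{cycles}}$. For that version Elboim and Sly \cite{ES22} proved that infinite cycles exist at large times on $\Z^d$, $d\ge5$, and Hammond \cite{H15} proved that the transition is unique on regular trees of high degree. Our argument uses the weight through lemma \ref{lem:LY}, and says nothing about the unweighted process.

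\appendix
\section*{Appendix. The Lee-Yang theorem}

We prove lemma \ref{lem:LY} by Asano's method \cite{A70}. To an operator $B$ on $(\C^2)^{\otimes\Lambda}$ attach the polynomial
\[
P_B(z,z')=\Big(\bigotimes_x(1,z_x)\Big)B\Big(\bigotimes_x(1,z'_x)^{T}\Big),
\]
and call $B$ \emph{stable} if $P_B$ has no zeros in the open unit polydisc.

If $a_0+a_1z+a_2z'+a_3zz'\ne0$ for $|z|,|z'|<1$, then putting $z=z'$ shows that $|a_3|\le|a_0|$ and $a_0\ne0$. So $a_0+a_3\zeta\ne0$ for $|\zeta|<1$. This step is called contracting $z$ with $z'$. Let $B$ and $B'$ be stable, and contract the second set of variables of $P_B$ with the first set of $P_{B'}$, site by site. We find that $B\operatorname{diag}(1,\zeta)^{\otimes\Lambda}B'$ is stable for $|\zeta|<1$. By Hurwitz's theorem $BB'$ is stable or zero.

Next, $1+\eta T_{xy}$ is stable for $\eta\ge0$. Up to factors which do not vanish, its polynomial is $\varphi(z_y)+\eta\varphi(z_x)$, where $\varphi(z)=(1+zz'_y)/(1+zz'_x)$. The image of the unit disc under $\varphi$ is a disc or a point, and it omits $0$. By convexity the sum is not zero. By Trotter's formula and Hurwitz's theorem, $e^{\beta A_s}$ is stable.

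Let $Q(\psi)=|\psi_1|^2-|\psi_2|^2$ on $\C^2$, and let $b\in\C^3$. The derivative of $Q$ along the flow $\psi'=(b\cdot\sigma)\psi$ is the Hermitian form of the matrix
\[
2\big(\Re b^3+\Im b^2\,\sigma^1-\Im b^1\,\sigma^2\big).
\]
So $e^{b\cdot\sigma}$ strictly increases $Q$ if $\Re b^3>|(\Im b^1,\Im b^2)|$. Likewise $1+uU=e^{uU}$ does not decrease $Q$ if $U\in\mathcal U$ and $\Im u\le0$. In the first case of the lemma we are thus looking at $\tr(e^{\beta A_s}\bigotimes_xg_x)$, where every $g_x$ strictly increases $Q$. Such a matrix maps $(1,z')^T$ with $|z'|\le1$ to a nonzero multiple of $(1,z'')^T$ with $|z''|<1$. Hence for some $r>1$ the polynomial of $e^{\beta A_s}\bigotimes_xg_x$ has no zeros with all $|z_x|<1$ and $|z'_x|<r$. Contract $z_x$ with $z'_x$ at every site. The result has no zeros with all $|\zeta_x|<r$, and its value at $\zeta\equiv1$ is the trace. The second case of the lemma follows from the first on conjugating by $\prod_x\sigma_x^1$, which commutes with $A_s$.\qed

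\end{document}
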